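\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Freezing of the sinh-Gordon model]{Freezing of the sinh-Gordon model and the free field between two walls}
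\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The sinh-Gordon model describes a scalar field in the plane with self-interaction $\cosh(2b\ph)$. Its fate beyond the self-dual point $b=1$ has been disputed: the conjectured scattering matrix suggests that $b$ and $1/b$ give the same theory, while other arguments suggest that the model becomes massless. We decide the question for the lattice model. For every $b>1$ the infinite volume field, seen on the scale of its correlation length, converges to one and the same massive, non-Gaussian field, namely that of the self-dual point. The discrete Gaussian free field between two distant hard walls has this limit as well. For both models we obtain the asymptotics of the mass and of the free energy, including logarithmic corrections. The proof combines Gaussian domination with the extreme value theory of the free field and a random walk representation.
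\end{abstract}

\maketitle

\section{Introduction and Results}

A free two-dimensional interface strays further and further from its mean position as its size grows. Between two parallel walls it cannot do so. Each encounter with a wall pushes it back, and the net effect resembles that of a restoring force: heights at distant points decorrelate exponentially fast. One says that the field acquires a mass, the inverse of its correlation length. When the walls are moved apart the correlation length diverges, and one may ask which continuum field is seen on this scale.

If the walls repel exponentially, the potential is $2\mu\cosh(2b\ph)$, and we are asking for the continuum limit of the sinh-Gordon model. For $b<1$ this is expected to be a massive integrable field theory that depends on $b$. For $b>1$ the usual renormalization breaks down, and the physics literature contains conflicting proposals. The case $b=\infty$ is the classical problem of a free field between hard walls, where the mass was known to leading exponential order. In this paper we determine the limit for all $1<b\le\infty$. Earlier work is discussed in Section~\ref{sec:other}; we first describe the model and the results.

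For finite $\Lambda\subset\Z^2$, let $\PP_\Lambda$ be the law of the discrete Gaussian free field. It lives on functions $\ph:\Z^2\to\R$ vanishing outside $\Lambda$, and has density proportional to $e^{-H}$, where
\[
H(\ph)=\frac1{4\pi}\sum_{\{x,y\}:\,x\sim y}(\ph_x-\ph_y)^2 .
\]
With this normalization, the variance at the centre of a box of side $n$ is $\log n+O(1)$. Given a wall profile $w:\R\to[0,\infty]$, we place walls at heights $\pm\ell$ by setting
\[
U_\ell(s)=w(s-\ell)+w(-s-\ell),\qquad V_\Lambda(\ph)=\sum_{x\in\Lambda}U_\ell(\ph_x),
\]
\begin{equation}\label{model}
\la F\ra_\Lambda=\frac1{Z_\Lambda}\E_\Lambda\big[Fe^{-V_\Lambda}\big],\qquad Z_\Lambda=\E_\Lambda\big[e^{-V_\Lambda}\big].
\end{equation}
Two conditions are imposed throughout.
\begin{enumerate}[label=\textbf{(A.\arabic*)},ref=(A.\arabic*)]
\item\label{A1} $w$ is nondecreasing and not identically zero, and there is $\gamma>2$ such that $w(t)=O(e^{\gamma t})$ as $t\to-\infty$.
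\item\label{A2} For all large $\ell$, the even function $U_\ell$ is nondecreasing on $[0,\infty)$.
\end{enumerate}
Our results on correlations need one more.
\begin{enumerate}[label=\textbf{(B)},ref=(B)]
\item\label{B} For all large $\ell$, the function $t\mapsto U_\ell(\sqrt t)$ is convex on $[0,\infty)$.
\end{enumerate}

\begin{example}\hfill
\begin{enumerate}
\item For $w(t)=e^{2bt}$ we get $U_\ell(s)=2\mu\cosh(2bs)$ with $\mu=e^{-2b\ell}$. This is the lattice sinh-Gordon model. All three conditions hold when $b>1$.
\item Let $w=0$ on $(-\infty,0]$ and $w=\infty$ elsewhere. Then \eqref{model} is the free field conditioned on $|\ph_x|\le\ell$ for all $x$. Again all three conditions hold.
\item The profile $w=\lambda\one_{(0,\infty)}$ with $0<\lambda<\infty$ gives a square well of finite depth. It satisfies \ref{A1} and \ref{A2}, but not \ref{B}.
\end{enumerate}
\end{example}

Next we describe the limit. A \emph{domain} will be a nonempty bounded open convex set $D\subset\R^2$. Under $\PP_D$, let $\Phi$ be the continuum free field in $D$ with zero boundary values, extended by zero. Its covariance is $\cG_D(v,v')\sim-\log|v-v'|$. With $\Phi_\varepsilon$ denoting circle averages, the limits in probability
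\begin{equation}\label{chaos}
M_\pm(\dd v)=\lim_{\varepsilon\to0}\varepsilon^2\sqrt{\log(1/\varepsilon)}\;e^{\pm2\Phi_\varepsilon(v)}\,\dd v
\end{equation}
are the critical chaos measures of $\pm\Phi$ on $D$; see \cite{DRSV14,Po21}. Put $M=M_++M_-$. The self-dual sinh-Gordon measure in $D$ is
\begin{equation}\label{selfdual}
\nu_D(\dd\Phi)=\frac1{\cZ_D}e^{-M(D)}\,\PP_D(\dd\Phi),\qquad \cZ_D=\E_D\big[e^{-M(D)}\big].
\end{equation}
The relevant length on the lattice turns out to be
\begin{equation}\label{length}
L=L(\ell)=c(w)^{-1/4}\,(\ell/2)^{3/8}\,e^{\ell/2},
\end{equation}
where the constant $c(w)\in(0,\infty)$ is defined in \eqref{cw}. We rescale space, but not the heights, and write
\[
\Phi_L(f)=\int_{\R^2}\ph_{\lfloor Lv\rfloor}\,f(v)\,\dd v .
\]
Convergence of fields means convergence of the joint laws and moments of finitely many such averages, with $f\in L^2(\R^2)$.

\begin{theorem}\label{thm:limit}
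Assume \ref{A1}, \ref{A2} and \ref{B}. For large $\ell$ the infinite volume measure $\la\cdot\ra=\lim_{\Lambda\uparrow\Z^2}\la\cdot\ra_\Lambda$ exists. As $\ell\to\infty$, the law of $\Phi_L$ under $\la\cdot\ra$ converges to
\[
\nu=\lim_{D\uparrow\R^2}\nu_D .
\]
In particular, the limit does not depend on $w$. It is a probability measure on $\mathcal S'(\R^2)$ that is invariant under Euclidean motions and is not Gaussian.
\end{theorem}

The mass of the lattice model is
\[
m(\ell)=-\lim_{n\to\infty}\frac1n\log\la\ph_{(0,0)}\ph_{(n,0)}\ra .
\]
To measure the decay of correlations under $\nu$, we use the covariance between the unit square $\square=[0,1)^2$ and a vertical strip,
\[
\Gamma(t)=\sum_{j\in\Z}\nu\big(\Phi(\one_\square)\,\Phi(\one_{\square+(t,j)})\big).
\]

\begin{theorem}\label{thm:mass}
There are $m_*,c,C\in(0,\infty)$ such that
\begin{equation}\label{pure}
ce^{-m_*t}\le\Gamma(t)\le Ce^{-m_*t}\qquad\text{for all }t\ge1 .
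\end{equation}
If $w$ satisfies \ref{A1}, \ref{A2} and \ref{B}, then as $\ell\to\infty$,
\[
m(\ell)=\frac{m_*+o(1)}{L(\ell)},\qquad \la\ph_0^2\ra=\frac\ell2+\frac38\log\ell+O(1).
\]
\end{theorem}

For the free energy no convexity is needed. Write $Z_n=Z_{(0,n)^2\cap\Z^2}$.

\begin{theorem}\label{thm:free}
Assume \ref{A1} and \ref{A2}. For large $\ell$ the limit $p(\ell)=-\lim_n n^{-2}\log Z_n$ exists, and
\[
p(\ell)=\frac{p_*+o(1)}{L(\ell)^2},\qquad\text{where}\quad p_*=\sup_{R>0}\frac{-\log\cZ_{(0,R)^2}}{R^2}\in(0,\infty).
\]
\end{theorem}

\begin{remark}\label{rem}\hfill
\begin{enumerate}
\item For the sinh-Gordon model with $b>1$, Theorem~\ref{thm:mass} says that
\[
m\sim C_b\,\mu^{1/(4b)}\,|\log\mu|^{-3/8}\qquad(\mu\to0).
\]
So the relation $m\propto\mu^{1/(2+2b^2)}$, which is predicted for $b<1$ (cf.\ \cite{Za95}), fails for $b>1$. Wick ordering at lattice spacing $\varepsilon$ corresponds to $\mu\propto\varepsilon^{2+2b^2}$. With that choice the physical mass $m/\varepsilon=\varepsilon^{(b-1)^2/(2b)+o(1)}$ vanishes in the limit.
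\item For hard walls we get $m\sim C\ell^{-3/8}e^{-\ell/2}$ and $p\sim C'\ell^{-3/4}e^{-\ell}$.
\item The two-point function controls other correlations too. If $F,F'$ are $1$-Lipschitz, then $\Phi_L(|f|)\pm F(\Phi_L(f))$ is increasing in $\ph$. The FKG inequality therefore gives, in the limit,
\[
\big|\Cov_\nu\big(F(\Phi(f)),F'(\Phi(g))\big)\big|\le\nu\big(\Phi(|f|)\Phi(|g|)\big).
\]
\item We do not compute $m_*$ or $p_*$. The formula of Destri and de Vega \cite{DdV91} at $b=1$ suggests that the universal ratio $\lim p/m^2=p_*/m_*^2$ equals $1/8$. We also leave open whether \ref{B} can be dropped from Theorems~\ref{thm:limit} and~\ref{thm:mass}.
\end{enumerate}
\end{remark}

Here is an outline of the argument. In a box of side comparable to $L$, a wall satisfying \ref{A1} is felt only by the few highest peaks of the field. Given the macroscopic field, these peaks form a Poisson process with intensity proportional to $M_+$. Averaging over them turns the wall into the factor $e^{-M_+(D)}$, whatever its profile. We show that the two walls act independently in this step, which leads to \eqref{selfdual}.

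The main task is to pass from such boxes to infinite volume, uniformly in $\ell$. The interaction is not small on scale $L$, and the limit $M(D)$ has infinite mean. We use Gaussian domination, introduced by Sellke \cite{Se22}, in the form in which Betz, Schmidt and Sellke \cite{BSS24} apply it to enhanced binding. A confining interaction is a product of symmetric quasi-concave factors. One can therefore insert a quadratic form block by block, and let the Gaussian correlation inequality decouple the blocks, however strong the interaction is. This proves Theorem~\ref{thm:free}. Gaussian domination also shows that the walls remove a fixed fraction of the variance in a single block. As in \cite{BSS24}, such a preliminary confinement is then upgraded by cutting paths. Our paths are those of the random walk representation of the field.

Section~\ref{sec:other} reviews related work. Section~\ref{sec:proofs} proves the three theorems, using two propositions whose proofs are deferred. The finite volume limit is established in Section~\ref{sec:finite}, and the random walk inequalities in Appendix~\ref{app}.

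\section{Other approaches to steep confining potentials}\label{sec:other}

\subsection{The sinh-Gordon model}
The scattering matrix conjectured for the model is invariant under $b\mapsto1/b$, although the action has no such symmetry. This suggests that the theory at $b>1$ is a copy of the one at $1/b$. Konik, L\'ajer and Mussardo \cite{KLM21} questioned this and argued that the model is massless for $b>1$. Bernard and LeClair \cite{BL22} proposed adding a background charge in this regime, which leads to massless flows. Our results concern the unmodified action with a lattice cutoff. The first item of Remark~\ref{rem} agrees with \cite{KLM21} when the interaction is Wick ordered. When $\mu$ is instead tuned to keep the mass finite, a massive theory results. It does not vary with $b$, as the duality would require.

The mathematical work known to us concerns $b<1$. Guillarmou, Gunaratnam and Vargas \cite{GGV24} constructed the model on a cylinder, and Barashkov, Oikarinen and Wong \cite{BOW24} studied its free energy. A mass gap was proved recently for the hierarchical model by Abdelghani, Bauerschmidt, Hofstetter and Zeitouni \cite{ABHZ26}. Abdelghani, Bauerschmidt, Bodineau and Dagallier \cite{ABBD26} obtained a construction and a mass gap in the plane from a log-Sobolev inequality.

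\subsection{Hard walls}
Bricmont, El Mellouki and Fr\"ohlich \cite{BEF86} showed that the two-dimensional free field between hard walls has a mass that is exponentially small in $\ell$, and a variance of order $\ell$. The sharpest result we know is due to Sakagawa \cite{Sa09}. In our normalization it states that $\log m(\ell)\sim-\ell/2$ and $\la\ph_0^2\ra\sim\ell/2$. This leaves an undetermined factor $e^{o(\ell)}$ in the correlation length, so it does not identify the scale on which a limit should be taken.

\subsection{Freezing}
Freezing was discovered by Derrida and Spohn \cite{DS88} for polymers on trees. Carpentier and Le Doussal \cite{CLD01} extended it, on the physical level, to log-correlated fields, and pointed out its relevance to the Liouville and sinh-Gordon models. Rigorous results are due to Madaule, Rhodes and Vargas \cite{MRV16} and, on the lattice, to Biskup and Louidor \cite{BiLo18,BiLo20}. They describe a single exponential of a Gaussian field in a bounded domain. The theorems of \cite{BiLo18,BiLo20} are an essential input here. What we add is the joint effect of two walls and the control of the interacting measure in infinite volume.

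\section{Proof of Main Results}\label{sec:proofs}

\subsection{Notation and correlation inequalities}
From now on $\ell$ is large. Constants $c,C>0$ may depend on $w$, but not on $\ell$ or on the volume. On $\Z^2$ we use the maximum norm. We write $\ph(f)=(\ph,f)=\sum_x\ph_xf(x)$ and $J=1/(2\pi)$, and $\Delta$ is the lattice Laplacian. The covariance of $\PP_\Lambda$ is $G^0_\Lambda=(-J\Delta)^{-1}$ with zero boundary values, and $G_\Lambda(x,y)=\la\ph_x\ph_y\ra_\Lambda$.

We use the following standard facts about the free field; see \cite{Bi20,LL10}. For $B\subset\Lambda$ there is the Markov decomposition $\ph=\ph^B+\psi$, where $\ph^B$ has law $\PP_B$, and $\psi$ is independent of $\ph^B$ and harmonic on $B$. The Cameron--Martin formula reads
\begin{equation}\label{CM}
\E_\Lambda\big[e^{\ph(f)}F(\ph)\big]=e^{(f,G^0_\Lambda f)/2}\,\E_\Lambda\big[F(\ph+G^0_\Lambda f)\big].
\end{equation}
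Both have continuum versions. By \eqref{chaos}, adding a continuous function $u$ to $\Phi$ multiplies $M_\pm$ by $e^{\pm2u}$. For every $\Lambda$,
\begin{equation}\label{green1}
\E_\Lambda(\ph_x-\ph_y)^2\le2\log(1+|x-y|)+C .
\end{equation}
If $\Lambda$ is a rectangle with sides at most $5n$ and $x,y\in\Lambda$, then
\begin{equation}\label{green2}
-C_\delta\le G^0_\Lambda(x,y)-\log\frac n{1+|x-y|}\le C,
\end{equation}
where the lower bound requires $x,y$ to be at distance at least $\delta n$ from $\Lambda^c$. Finally, the measures $M_\pm$ are almost surely finite, free of atoms, positive on open subsets of $D$, and zero on any given Lebesgue null set \cite{BiLo20}.

Call a function \emph{confining} if it is a finite product of bounded, nonnegative, even functions with convex superlevel sets. By \ref{A2}, $e^{-V_B}$ is confining for every finite $B$. A confining function is a mixture of indicators of symmetric convex sets. So the Gaussian correlation inequality of Royen \cite{Ro14} and the inequality of Anderson \cite{An55} take the following form.

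\begin{theorem}\label{gci}
Let $\mathbb Q$ be a centred Gaussian measure on $\R^d$, let $F,F'$ be confining, and let $u\in\R^d$. Then
\[
\mathbb Q(FF')\ge\mathbb Q(F)\,\mathbb Q(F')\qquad\text{and}\qquad\mathbb Q\big(F(\cdot+u)\big)\le\mathbb Q(F).
\]
\end{theorem}

We refer to the first inequality as (GCI). We say that $\Lambda=\Lambda_L$ \emph{approximates} a domain $D$ if $\Lambda=LD_L\cap\Z^2$ for convex sets $D_L$ that tend to $D$ in Hausdorff distance. The next statement is proved in Section~\ref{sec:finite}. The choice \eqref{length} corresponds to $\sigma=1$ in it.

\begin{proposition}\label{prop:finite}
Assume \ref{A1}. Let $\ell,L\to\infty$ in such a way that
\[
c(w)L^4(\log L)^{-3/2}e^{-2\ell}\to\sigma\in(0,\infty),
\]
and let $\Lambda$ approximate $D$. Then for every bounded measurable $f$,
\[
\E_\Lambda\big[e^{\Phi_L(f)-V_\Lambda}\big]\longrightarrow\E_D\big[e^{\Phi(f)-\sigma M(D)}\big].
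\]
\end{proposition}

For $z\notin B$ put
\[
K_B(x,z)=J\sum_{x'\in B:\,x'\sim z}G_B(x,x'),\qquad s_B(x)=\sum_{z\notin B}K_B(x,z),
\]
and let $K_B(x,z)=0$ for $z\in B$. Without walls, $K_B(x,\cdot)$ would be the exit distribution of a random walk started at $x\in B$. With walls, $s_B(x)$ plays the role of the probability that the walk survives until it leaves $B$. The following inequalities are proved in Appendix~\ref{app}. Part (iii) is the Simon--Lieb inequality \cite{Si80,Li80,BFS82}.

\begin{proposition}\label{prop:walk}
Assume \ref{A1}, \ref{A2} and \ref{B}, and let $B\subset\Lambda$ be finite.
\begin{enumerate}[label=(\roman*)]
\item The moments $\la\ph_{x_1}\cdots\ph_{x_n}\ra_\Lambda$ are nonnegative and increase with $\Lambda$.
\item For $x\in\Lambda$, the function $k_\Lambda(x,\cdot)=\delta_x+J\Delta G_\Lambda(x,\cdot)$ is nonnegative on $\Lambda$, and
\[
G^0_\Lambda-G_\Lambda=k_\Lambda G^0_\Lambda,\qquad s_\Lambda(x)=1-\sum_{z\in\Lambda}k_\Lambda(x,z).
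\]
\item For $x\in B$ and all $y$, we have $G_\Lambda(x,y)\le G_B(x,y)+(K_BG_\Lambda)(x,y)$.
\item If $f\ge0$ is supported in $B$, then $\la e^{\ph(f)}\ra_\Lambda\le e^{(f,G_\Lambda f)/2}$ and
\[
\la e^{\ph(f)}\ra_B\le\la e^{\ph(f)}\ra_\Lambda\le e^{(f,K_BG_\Lambda f)/2}\,\la e^{\ph(f)}\ra_B .
\]
\end{enumerate}
\end{proposition}

\subsection{Gaussian domination and proof of Theorem \ref{thm:free}}
The following lemma compares the free energy with that of a single box. Its error term does not depend on the potential at all.

\begin{lemma}\label{lem:free}
The limit $p(\ell)$ exists. For each $\delta\in(0,1)$ there are $C_\delta$ and $n_\delta$, depending only on $\delta$, such that for $n\ge n_\delta$ and $h=\lceil\delta n\rceil$,
\[
-\log Z_n\le n^2p(\ell)\le C_\delta-\log Z_{n+2h}.
\]
\end{lemma}

\begin{proof}
The box $(0,N)^2$ contains $\lfloor N/n\rfloor^2$ translates of $(0,n)^2$ that are separated by lattice lines. Drop the potential outside these translates, condition on the field there, and apply Anderson's inequality in each translate. This gives $Z_N\le Z_n^{\lfloor N/n\rfloor^2}$. Hence $p(\ell)$ exists and equals $\sup_n(-n^{-2}\log Z_n)$, which is the first inequality.

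For the second, tile $[0,qn)^2\cap\Z^2$ by $q^2$ translates $Q_i$ of $[0,n)^2\cap\Z^2$, numbered so that consecutive ones share a side. Let $\hat Q_i$ be the corresponding translates of $(-h,n+h)^2\cap\Z^2$, and let $\Lambda=(-h,qn+h)^2\cap\Z^2$. By the Markov decomposition and Anderson's inequality,
\[
Z_{qn}\ge\E_\Lambda\Big[\prod_ie^{-V_{Q_i}}\Big].
\]
Let $\ph=\ph^i+\psi^i$ be the Markov decomposition in $\hat Q_i$, and let $\xi_i$ be the value of $\psi^i$ at the lower left corner of $Q_i$. We introduce the centred Gaussian measures
\[
\tilde\PP\propto e^{-\sum_i\xi_i^2/2}\,\PP_\Lambda,\qquad\tilde\PP_i\propto e^{-\xi_i^2/2}\,\PP_\Lambda .
\]
Now apply (GCI) twice: under $\tilde\PP$ to separate the blocks, and under $\tilde\PP_i$ to remove the factors $e^{-\xi_j^2/2}$ with $j\ne i$. We obtain
\begin{equation}\label{factor}
Z_{qn}\ge\E_\Lambda\big[e^{-\sum_i\xi_i^2/2}\big]\,\tilde\PP\Big(\prod_ie^{-V_{Q_i}}\Big)\ge\E_\Lambda\big[e^{-\sum_i\xi_i^2/2}\big]\prod_i\tilde\PP_i\big(e^{-V_{Q_i}}\big).
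\end{equation}

We first estimate the cost of the quadratic form. The variance of $\psi^i_x-\psi^i_y$ is that of $\ph_x-\ph_y$ minus that of $\ph^i_x-\ph^i_y$. So \eqref{green1} and \eqref{green2} give
\begin{equation}\label{psivar}
\E_\Lambda(\psi^i_x-\xi_i)^2\le C_\delta\qquad\text{if }\dist(x,Q_i)\le3h/4 .
\end{equation}
Let $x\in Q_i$ be adjacent to $Q_{i+1}$, and put $R=\hat Q_i\cap\hat Q_{i+1}$. For $j\in\{i,i+1\}$, the variance of $\ph^j_x-\ph^R_x$ is $G^0_{\hat Q_j}(x,x)-G^0_R(x,x)\le C_\delta$. Thus $\psi^i_x-\psi^{i+1}_x=\ph^{i+1}_x-\ph^i_x$ has bounded variance, and \eqref{psivar} yields $\Var(\xi_{i+1}-\xi_i)\le C_\delta$.

Let $\zeta$ be the sum of $\xi$ and an independent standard Gaussian vector. Hadamard's inequality, applied to the covariance matrix of $(\zeta_1,\zeta_2-\zeta_1,\zeta_3-\zeta_2,\dots)$, shows that
\begin{equation}\label{cost}
\E_\Lambda\big[e^{-\sum_i\xi_i^2/2}\big]=(\det\Cov\zeta)^{-1/2}\ge\big(C\log(qn)\big)^{-1/2}e^{-C_\delta q^2}.
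\end{equation}

It remains to treat one block. Under $\tilde\PP_i$, the field $\ph^i$ still has law $\PP_{\hat Q_i}$ and is independent of $\psi^i$. Variances are no larger than under $\PP_\Lambda$, and that of $\xi_i$ is at most $1$. Hence $\psi^i_x$ has variance at most $C_\delta$ within distance $3h/4$ of $Q_i$. By the gradient estimate for harmonic functions, applied with values in $L^2(\tilde\PP_i)$, the nearest neighbour differences of $\psi^i$ have variance at most $C_\delta n^{-2}$ within distance $h/2$ of $Q_i$.

Let $\chi$ be a $C/h$-Lipschitz cutoff that equals $1$ on $Q_i$ and vanishes beyond distance $h/3$. Then $u=\chi\psi^i$ satisfies $\tilde\PP_i(H(u))\le C_\delta$. For even $F\ge0$ and deterministic $u$ supported in $\hat Q_i$, formula \eqref{CM} gives
\[
\E_{\hat Q_i}F(\ph+u)=e^{-H(u)}\,\E_{\hat Q_i}\big[F(\ph)\cosh\big(\ph(J\Delta u)\big)\big]\ge e^{-H(u)}\,\E_{\hat Q_i}F .
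\]
Conditioning on $\psi^i$ and using Jensen's inequality, we find $\tilde\PP_i(e^{-V_{Q_i}})\ge e^{-C_\delta}Z_{n+2h}$. Insert this and \eqref{cost} into \eqref{factor}, and let $q\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Put $p_R=-R^{-2}\log\cZ_{(0,R)^2}\in(0,\infty)$. Lemma~\ref{lem:free} with $n=\lfloor RL\rfloor$ and Proposition~\ref{prop:finite} with $f=0$ give
\[
p_R\le\liminf_{\ell\to\infty}L^2p(\ell)\le\limsup_{\ell\to\infty}L^2p(\ell)\le\frac{C_\delta}{R^2}+(1+2\delta)^2p_{(1+2\delta)R}.
\]
So the upper limit is finite, and the lower limit is at least $p_*=\sup_Rp_R$. In particular $p_*<\infty$. Now bound $p_{(1+2\delta)R}$ by $p_*$, and let first $R\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{Confinement in a single block}
For the rest of Section~\ref{sec:proofs} we also assume \ref{B}. Let $D_0=(-1,1)^2$ and $B_L=LD_0\cap\Z^2$.

\begin{lemma}\label{lem:block}
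There is $\kappa>0$ such that for every large $\ell$, some $x_0\in B_L$ satisfies $s_{B_L}(x_0)\le1-\kappa$. Moreover, $\sum_{x,y}G_{B_L}(x,y)\ge cL^4$.
\end{lemma}

\begin{proof}
Let $X_L=\Phi_L(1)=L^{-2}\sum_{x\in B_L}\ph_x$ and $X=\Phi(1)$. By Proposition~\ref{prop:finite}, the Laplace transform of $X_L$ under $\la\cdot\ra_{B_L}$ converges to that of $X$ under $\nu_{D_0}$. So the laws and moments converge. Since $\nu_{D_0}(X^2)>0$, the second claim follows.

By (GCI),
\[
\la\one_{\{|X_L|\le t\}}\ra_{B_L}\ge\PP_{B_L}(|X_L|\le t)\qquad\text{for all }t>0 .
\]
Thus $|X|$ is stochastically smaller under $\nu_{D_0}$ than under $\PP_{D_0}$. The two laws are different. Indeed, $u=\cG_{D_0}1$ is positive in $D_0$, so the Cameron--Martin formula gives
\[
\frac{\nu_{D_0}(e^{tX})}{\E_{D_0}[e^{tX}]}\le\frac1{\cZ_{D_0}}\E_{D_0}\Big[\exp\Big(-\int e^{2tu}\,\dd M_+\Big)\Big]\longrightarrow0\qquad(t\to\infty),
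\]
and $X$ is symmetric under both measures. It follows that $\nu_{D_0}(X^2)<\E_{D_0}[X^2]$. With Proposition~\ref{prop:walk}(ii) and $\sum_yG^0_{B_L}(z,y)\le CL^2$, we get for large $\ell$
\[
cL^4\le\sum_{x,y\in B_L}(G^0_{B_L}-G_{B_L})(x,y)\le CL^2\sum_{x\in B_L}\big(1-s_{B_L}(x)\big).
\]
Since $|B_L|\le CL^2$, this proves the first claim.
\end{proof}

\begin{corollary}\label{cor:decay}
For large $\ell$, the limit $\la\cdot\ra$ exists and is translation invariant. There is $a>0$ such that its two-point function $G$ satisfies
\begin{gather}
\sum_ye^{a|y|/L}G(0,y)\le CL^2,\qquad\sum_{j\in\Z}G(0,(0,j))\le CL,\label{decay}\\
G(x,y)\le C\quad\text{if }|x-y|\ge L/4.\label{pointwise}
\end{gather}
Moreover, for every finite $\Lambda$ and $x\in\Lambda$,
\begin{equation}\label{survival}
s_\Lambda(x)\le Ce^{-a\dist(x,\Lambda^c)/L}.
\end{equation}
\end{corollary}

\begin{proof}
Let $B=B_L-x_0$, and define $K(x,z)=K_B(0,z-x)$ and $g(x,y)=G_B(0,y-x)$. Both kernels have range at most $3L$, and $K$ has total mass at most $1-\kappa$. Let $\Lambda$ be finite and $x\in\Lambda$. Proposition~\ref{prop:walk}(iii) for the set $(x+B)\cap\Lambda$, together with (i), gives
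\begin{equation}\label{renewal}
G_\Lambda(x,y)\le g(x,y)+(KG_\Lambda)(x,y).
\end{equation}
This is trivially true for $x\notin\Lambda$. Iterating, we get $G_\Lambda\le\sum_{n\ge0}K^ng$.

By (ii) we have $g(0,\cdot)\le G^0_B(0,\cdot)$. The latter is the expected occupation measure of a random walk until it leaves $B$. Its total mass is at most $CL^2$, and its mass on any vertical line is at most $CL$. If we choose $a$ with $(1-\kappa)e^{3a}<1$, then \eqref{decay} follows for $G_\Lambda$, uniformly in $\Lambda$. By (i) and the first bound in (iv), all moments converge as $\Lambda\uparrow\Z^2$ and determine a measure. The limit does not depend on the exhaustion, so it is translation invariant.

By (ii), $G(x,\cdot)$ is subharmonic away from $x$. Let $|x-y|\ge L/4$ and $L/16\le r\le L/8$. Then $G(x,y)$ is at most $C/L$ times the sum of $G(x,\cdot)$ over the boundary of the square of radius $r$ around $y$. Averaging over $r$ and using \eqref{decay} proves \eqref{pointwise}.

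Finally, if $\dist(x,\Lambda^c)>4L$, then $g(x,y)=0$ for all $y$ adjacent to $\Lambda^c$. Summing \eqref{renewal} over the boundary edges of $\Lambda$ gives $s_\Lambda(x)\le(Ks_\Lambda)(x)$ for such $x$. Since $s_\Lambda\le1$, iteration yields \eqref{survival}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:limit}}
We have $\Phi_L(f)=\ph(f_L)$, where $f_L(x)$ is the integral of $f$ over $(x+\square)/L$. In particular $\sum_xf_L(x)^2\le L^{-2}\|f\|_2^2$. By Proposition~\ref{prop:walk}(i), (iv) and \eqref{decay},
\begin{equation}\label{subgauss}
\la e^{\Phi_L(f)}\ra\le\la e^{\Phi_L(|f|)}\ra\le e^{C\|f\|_2^2}.
\end{equation}
The same bound holds in finite volume, and hence for every $\nu_D$.

Let $f\ge0$ be bounded, with compact support in a domain $D$, and let $B=LD\cap\Z^2$. Letting $\Lambda\uparrow\Z^2$ in Proposition~\ref{prop:walk}(iv) gives
\begin{equation}\label{sandwich}
0\le\log\la e^{\Phi_L(f)}\ra-\log\la e^{\Phi_L(f)}\ra_B\le\tfrac12(f_L,K_BGf_L).
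\end{equation}
By \eqref{decay} we have $Gf_L\le C\|f\|_\infty$. So by \eqref{survival}, the right side is at most
\[
C\|f\|_1\|f\|_\infty\,e^{-c\dist(\supp f,D^c)},
\]
uniformly in $\ell$. On the other hand, $\la e^{\Phi_L(f)}\ra_B\to\nu_D(e^{\Phi(f)})$ by Proposition~\ref{prop:finite}. Hence the two limits
\[
\lim_{\ell\to\infty}\la e^{\Phi_L(f)}\ra\qquad\text{and}\qquad\lim_{D\uparrow\R^2}\nu_D(e^{\Phi(f)})
\]
exist and agree.

Take $f=\sum_it_if_i$ with $t_i\ge0$ and $f_i$ as above. By \eqref{subgauss}, the joint laws of the averages against the $f_i$ are tight, and every limit point has an entire Laplace transform. This transform is determined by its values for $t_i\ge0$, so the laws and moments converge. Linearity and \eqref{subgauss} extend the convergence to all $f_i\in L^2(\R^2)$, and Minlos' theorem provides the measure $\nu$. A Euclidean motion $\tau$ carries $\nu_D$ to $\nu_{\tau D}$, so $\nu$ is invariant.

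It remains to show that $\nu$ is not Gaussian. We work in $D_0$. As $M_+$ is finite, Fubini's theorem gives a point $z$ with $|z|<1/4$ for which $\int|v-z|^{-1}M_+(\dd v)<\infty$ almost surely. For $r<1/4$ let $f_r$ be the uniform probability density on the disc $\mathbb D(z,r)$, and put $X_r=\Phi(f_r)$. The function $u_r=\cG_{D_0}f_r$ is nonnegative and equals $-\log(|v-z|\vee r)+O(1)$.

For $f=tf_r$, the right side of \eqref{sandwich} is at most $Ct^2$, uniformly in $r$, by \eqref{pointwise}. Letting $\ell\to\infty$ and using the Cameron--Martin formula, we get for $t>0$
\[
\log\nu(e^{tX_r})=\frac{t^2}2\E_{D_0}[X_r^2]+\log R_r(t)+O(t^2),
\]
where
\[
R_r(t)=\frac1{\cZ_{D_0}}\E_{D_0}\exp\Big(-\int e^{2tu_r}\dd M_+-\int e^{-2tu_r}\dd M_-\Big).
\]
If $\nu$ were Gaussian, it would be centred, and $\log\nu(e^{tX_r})$ would be proportional to $t^2$. This would force
\begin{equation}\label{ifgauss}
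\log R_r(3)=36\log R_r(1/2)+O(1)\qquad(r\to0).
\end{equation}

By the choice of $z$, the quantity $R_r(1/2)$ is bounded away from zero. To estimate $R_r(3)$, use the Markov decomposition in $\mathbb D(z,2r)$, with harmonic part $\Psi$. By scaling in \eqref{chaos},
\[
M_+(\mathbb D(z,r))\ge r^4\,Y_r\,\exp\Big(2\inf_{\mathbb D(z,r)}\Psi\Big),
\]
where $Y_r>0$ has a law that does not depend on $r$. The Gaussian variable $\Psi(z)$ has variance $\log(1/r)+O(1)$, and the oscillation of $\Psi$ on $\mathbb D(z,r)$ is tight. So $M_+(\mathbb D(z,r))\ge r^5$ with probability tending to one. On this event $\int e^{6u_r}\dd M_+\ge c/r$. Hence $R_r(3)\to0$, contradicting \eqref{ifgauss}. \qed

\subsection{Proof of Theorem \ref{thm:mass}}
Convergence of the fields does not by itself imply convergence of their decay rates. We therefore bound
\[
S(n)=\sum_{j\in\Z}G(0,(n,j))
\]
from both sides by a pure exponential, with constants independent of $\ell$. The use of Proposition~\ref{prop:walk}(iii) to prove continuity of a mass goes back to \cite{Si80,Li80}.

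\emph{Step 1: the upper bound.} The measure $\la\cdot\ra$ is a limit of nearest neighbour ferromagnets, along boxes that we may choose symmetric about any given vertical line $\{x_1=i/2\}$, $i\in\Z$. So it is reflection positive in all these lines. The resulting transfer operator lies between $0$ and $1$ and commutes with vertical shifts. This gives the usual spectral representation (see e.g.\ \cite{So82})
\[
G(0,(n,j))=\int\lambda^{|n|}e^{ikj}\,\varrho(\dd\lambda,\dd k),
\]
with a finite positive measure $\varrho$ on $[0,1]\times[-\pi,\pi]$. Thus the limit $m=m(\ell)$ exists, and $\lambda\le e^{-m}$ on the support of $\varrho$. Sum over $j$ with the weights $(1-|j|/N)_+$, whose Fourier transform is nonnegative, and let $N\to\infty$. With \eqref{decay}, we find
\begin{equation}\label{Supper}
G(0,(n,0))\le S(n)\le e^{-m|n|}S(0)\le CLe^{-m|n|}.
\end{equation}
In particular $S$ has decay rate exactly $m$. By \eqref{decay}, $m\ge a/L$. By Lemma~\ref{lem:block} and \eqref{Supper},
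\[
cL^2\le\sum_{n\in\Z}S(n)\le CL(1+2/m).
\]
Therefore $a\le mL\le C$.

\emph{Step 2: the lower bound.} Fix $n\ge1$. Let $G'$ be the limit of $G_{\Lambda\cap\{x_1<n\}}$ as $\Lambda\uparrow\Z^2$, and put $T(i)=\sum_jG'(0,(i,j))$. Then $T\le S$ and $T(n)=0$. Summing Proposition~\ref{prop:walk}(iii) over a vertical line gives
\[
S(n+i)\le J\,T(n-1)\,S(i)\qquad(i\ge0).
\]
Iterating this and comparing decay rates, we get $e^{-mn}\le JT(n-1)$. By Proposition~\ref{prop:walk}(ii), $T$ is convex on $\{0,\dots,n\}$. Hence $T(n-1)\le T(n-h)/h\le S(n-h)/h$ for $1\le h\le n$. Choosing $h=\lceil L\rceil$ and $n=i+h$, and using $mL\le C$, we obtain
\begin{equation}\label{Slower}
S(i)\ge cLe^{-mi}\qquad(i\ge0).
\end{equation}

\emph{Step 3: the limit.} Define $\Gamma_\ell$ like $\Gamma$, with $\Phi_L$ under $\la\cdot\ra$ in place of $\Phi$ under $\nu$. Then
\[
\Gamma_\ell(t)=\frac1L\int_0^1\dd s\int_t^{t+1}\dd s'\;S\big(\lfloor Ls'\rfloor-\lfloor Ls\rfloor\big).
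\]
By \eqref{Supper} and \eqref{Slower}, we have $ce^{-mLt}\le\Gamma_\ell(t)\le Ce^{-mLt}$ for $t\ge1$. Theorem~\ref{thm:limit} gives $\Gamma_\ell(t)\to\Gamma(t)$, because by \eqref{decay} the $j$-th term of the sum is at most $Ce^{-a|j|}$. So every limit point $m_*\in[a,C]$ of $mL$ satisfies \eqref{pure}. Only one number can do so, and it depends on $\nu$ alone. Hence $mL\to m_*$.

\emph{Step 4: the variance.} By \eqref{length}, we have to show $G(0,0)=\log L+O(1)$. Proposition~\ref{prop:walk}(iii) and \eqref{pointwise} give
\[
G(0,0)\le G^0_{B_L}(0,0)+C\le\log L+C .
\]
For the converse, let $z\in B'=\{x:|x|\le L/2\}$, and put $u_z=G^0_{B_L}(z,\cdot)$. Apply the first bound of Proposition~\ref{prop:walk}(iv) to $f=\delta_z/\gamma$, with $\gamma$ from \ref{A1}. Using \eqref{CM} and $Z_{B_L}\le1$, we get
\begin{equation}\label{varlower}
G(0,0)\ge G_{B_L}(z,z)\ge G^0_{B_L}(z,z)+2\gamma^2\log\E_{B_L}\big[e^{-V_{B_L}(\ph+u_z/\gamma)}\big].
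\end{equation}
In view of \eqref{green2}, it suffices to bound the last expectation from below for one $z\in B'$.

Choose $t_0$ and $\lambda_0$ with $w(t)\le\lambda_0e^{\gamma t}$ for $t\le t_0$, and put $\delta_0=e^{\gamma t_0}$. For $\lambda\ge\lambda_0$ and any real numbers $y_i$,
\[
e^{-\sum_iw(y_i)}\ge e^{-\lambda\sum_ie^{\gamma y_i}}-e^{-\lambda\delta_0},
\]
because the right side is negative as soon as some $y_i$ exceeds $t_0$. By \eqref{green2}, the average of $e^{u_z(x)}$ over $z\in B'$ is at most a constant $C_1$, for every $x$. Jensen's inequality now shows that the average over $z$ of the expectation in \eqref{varlower} is at least
\[
\E_{B_L}\exp\Big(-C_1\lambda\sum_{x\in B_L}\sum_\pm e^{\gamma(\pm\ph_x-\ell)}\Big)-e^{-\lambda\delta_0}.
\]
Apply Proposition~\ref{prop:finite} to the profile $e^{\gamma t}$, with $\ell$ replaced by $\ell-\gamma^{-1}\log(C_1\lambda)$. The first term converges to $\E_{D_0}\exp(-C_2\lambda^{2/\gamma}M(D_0))\ge\frac12e^{-C_3\lambda^{2/\gamma}}$, where $C_2$ and $C_3$ do not depend on $\lambda$. Since $\gamma>2$, this exceeds $2e^{-\lambda\delta_0}$ for a large fixed $\lambda$. \qed

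\section{Proof of Proposition \ref{prop:finite}}\label{sec:finite}

Put $a_L=2\log L-\frac34\log\log L$. We need the following results of Biskup and Louidor, translated to our normalization. Part (a) is \cite[Corollary 2.2]{BiLo18}, combined with the identification of the intensity measure with critical chaos in \cite{BiLo20}. For the equivalence of the different constructions of that chaos, see \cite{Po21}. Part (b) is contained in \cite[Theorem 2.6]{BiLo18}.\footnote{These papers use an integer scale $N$ and lattice sets inside $ND$. Since $D$ is convex, our sets are of that form after a lattice translation, for a suitable $N=(1+o(1))L$. Then $a_N-a_L\to0$.}

\begin{theorem}\label{thm:BL}
There is a finite nonzero measure $\rho$ on $\{\theta\in[0,\infty)^{\Z^2}:\theta_0=0\}$ with the following property. Let $\Lambda$ approximate a domain $D$, and let $\ph$ have law $\PP_\Lambda$.
\begin{enumerate}[label=(\alph*)]
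\item The point process $\sum_{x\in\Lambda}\delta_{(x/L,\,\ph_x-a_L)}$ converges in law, in the vague topology on $\R^2\times(-\infty,\infty]$, to the locally finite process
\[
\sum_i\sum_{z\in\Z^2}\delta_{(v_i,\,h_i-\theta^i_z)}.
\]
Given $M_+$, the triples $(v_i,h_i,\theta^i)$ form a Poisson process with intensity $M_+(\dd v)\otimes e^{-2h}\dd h\otimes\rho(\dd\theta)$.
\item For every $\gamma'>2$, the sums $\sum_{x\in\Lambda}e^{\gamma'(\ph_x-a_L)}$ are tight.
\end{enumerate}
\end{theorem}

The constant in \eqref{length} is
\begin{equation}\label{cw}
c(w)=\int\rho(\dd\theta)\int_\R\Big(1-e^{-\sum_zw(h-\theta_z)}\Big)e^{-2h}\,\dd h .
\end{equation}
The hypothesis of Proposition~\ref{prop:finite} says that $c(w)e^{2(a_L-\ell)}\to\sigma$. For $A\subset\R^2$ we write
\[
V_A^\pm(\ph)=\sum_{x\in\Lambda\cap LA}w(\pm\ph_x-\ell).
\]
We begin with a single wall.

\begin{lemma}\label{lem:one}
Under \ref{A1} we have $0<c(w)<\infty$. In the setting of Proposition~\ref{prop:finite}, let $A$ be a Borel set whose boundary has Lebesgue measure zero. Let $u$ be continuous on $\bar A$, and suppose that $u_L(x)-u(x/L)\to0$ uniformly on $\Lambda\cap LA$. Then
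\[
\E_\Lambda\big[e^{-V_A^+(\ph+u_L)}\big]\longrightarrow\E_D\exp\Big(-\sigma\int_Ae^{2u}\,\dd M_+\Big).
\]
\end{lemma}

\begin{proof}
Let $w_K=w\one_{[-K,\infty)}$ and $y_x=\ph_x-a_L+u(x/L)$. The function $e^{-w_K}$ has countably many discontinuities. Almost surely, the limit process in Theorem~\ref{thm:BL}(a) has no point over $\partial A$, and no point whose height, shifted by $u$, is one of these discontinuities. The exponential formula for Poisson processes therefore gives
\begin{equation}\label{truncated}
\E_\Lambda\exp\Big(-\sum_{x\in\Lambda\cap LA}w_K(y_x)\Big)\longrightarrow\E_D\exp\Big(-c(w_K)\int_Ae^{2u}\,\dd M_+\Big).
\end{equation}
We have $c(w_K)\uparrow c(w)$, and $c(w)>0$ because $w\not\equiv0$.

Take $A=\R^2$ and let $u$ be a very negative constant. By Theorem~\ref{thm:BL}(b) and \ref{A1}, $\sum_xw(y_x)\le1$ with probability at least $1/2$. So the right side of \eqref{truncated} is at least $1/(2e)$ for all $K$. As $M_+(D)>0$, this shows $c(w)<\infty$.

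Return to general $A$ and $u$, and fix $2<\gamma'<\gamma$. For large $K$,
\[
\sum_{x:\,y_x<-K}w(y_x)\le Ce^{-(\gamma-\gamma')K}\sum_xe^{\gamma'y_x}.
\]
By Theorem~\ref{thm:BL}(b), this tends to zero in probability as $K\to\infty$, uniformly in $L$. Hence \eqref{truncated} holds with $w$ in place of $w_K$.

Finally, $u_L+a_L-\ell$ is uniformly close to $u+\frac12\log(\sigma/c(w))$. Since $w$ is monotone, we can compare with this function shifted by $\pm\varepsilon$, and let $\varepsilon\to0$.
\end{proof}

The lower wall is covered by the symmetry $\ph\mapsto-\ph$. To treat both walls together we divide $D$ into small squares. In each of them, the FKG inequality makes it unlikely that both walls are felt.

\begin{proof}[Proof of Proposition \ref{prop:finite}]
The functions $u_L=G^0_\Lambda f_L$ are bounded by a constant $u_*$. After rescaling, they converge locally uniformly in $D$ to the continuous function $u=\cG_Df$. Also, the variance of $\Phi_L(f)$ converges to that of $\Phi(f)$. By \eqref{CM} and its continuum version, it is thus enough to prove
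\begin{equation}\label{goal}
\E_\Lambda\big[e^{-V_\Lambda(\ph+u_L)}\big]\longrightarrow\E_D\big[F_+^DF_-^D\big],\quad\text{where }F_\pm^A=\exp\Big(-\sigma\int_Ae^{\pm2u}\,\dd M_\pm\Big).
\end{equation}

Fix $j\in\mathbb N$ and $\eta\in(0,1)$. Let $Q$ range over the open dyadic squares of side $2^{-j}$ whose closure lies in $D$. Let $Q^\eta$ be the closed concentric square of side $(1-\eta)2^{-j}$, and put $A=\bigcup_QQ^\eta$. We take the limits $L\to\infty$, $\eta\to0$ and $j\to\infty$ in this order, and call a term negligible if it vanishes in this iterated limit.

The measure $M$ is finite and does not charge the dyadic lines, so $M(D\setminus A)$ tends to zero almost surely. By Lemma~\ref{lem:one} for the set $A^c$ and the constant shift $u_*$, the quantities $\E_\Lambda[1-e^{-V^\pm_{A^c}(\ph+u_L)}]$ are negligible. We may therefore replace $V_\Lambda$ by $V_A^++V_A^-$ in \eqref{goal}.

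The sets $\Lambda_Q=\{x\in\Z^2:\dist(x,(LQ)^c)\ge1\}$ approximate the squares $Q$, and no two of them are adjacent. Hence we have Markov decompositions into independent fields,
\[
\ph=\psi+\sum_Q\ph^{\Lambda_Q},\qquad\Phi=\Psi_j+\sum_Q\Phi^Q .
\]
The rescaled field $\psi$ converges in law to $\Psi_j$, uniformly on $A$; see \cite[Lecture 4]{Bi20}. By Skorokhod's representation we may assume that this convergence holds almost surely. Put
\[
Y_Q^\pm=e^{-V^\pm_{Q^\eta}(\ph+u_L)},\qquad\alpha_Q=\E[1-Y_Q^+\mid\psi],\qquad\beta_Q=\E[1-Y_Q^-\mid\psi].
\]
Given $\psi$, the variable $1-Y_Q^+$ is increasing in $\ph^{\Lambda_Q}$, and $1-Y_Q^-$ is decreasing. By the FKG inequality, the conditional expectation of their product lies in $[0,\alpha_Q\beta_Q]$. Equivalently,
\[
0\le(1-\alpha_Q)(1-\beta_Q)-\E[Y_Q^+Y_Q^-\mid\psi]\le\alpha_Q\beta_Q .
\]
Different squares are independent given $\psi$. Exchanging one factor at a time, we get
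\begin{equation}\label{decouple}
\begin{split}
0&\le\prod_Q(1-\alpha_Q)(1-\beta_Q)-\E\Big[\prod_QY_Q^+Y_Q^-\,\Big|\,\psi\Big]\\
&\le\sum_Q\alpha_Q\beta_Q\prod_{Q'\ne Q}(1-\beta_{Q'})\le\max_Q\alpha_Q .
\end{split}
\end{equation}
The last step holds because $\sum_Q\beta_Q\prod_{Q'\ne Q}(1-\beta_{Q'})$ is the probability that exactly one of a family of independent events occurs.

On $Q$, the measure $M_\pm$ equals $e^{\pm2\Psi_j}$ times the chaos measure of $\pm\Phi^Q$. So Lemma~\ref{lem:one}, applied in $Q$ with the shifts $\pm(\psi+u_L)$, shows that as $L\to\infty$,
\[
1-\alpha_Q\to\E_D\big[F_+^{Q^\eta}\mid\Psi_j\big],\qquad1-\beta_Q\to\E_D\big[F_-^{Q^\eta}\mid\Psi_j\big].
\]
In particular,
\[
\limsup_{L\to\infty}\E\big[\max_Q\alpha_Q\big]\le\E_D\Big[1-\exp\Big(-\sigma e^{2u_*}\max_QM_+(Q)\Big)\Big].
\]
This tends to zero as $j\to\infty$, because $M_+$ is finite and has no atoms. By \eqref{decouple} and the independence of the fields $\Phi^Q$, the left side of \eqref{goal} thus differs by a negligible term from
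\[
\E_D\Big[\E_D\big[F_+^A\mid\Psi_j\big]\;\E_D\big[F_-^A\mid\Psi_j\big]\Big].
\]

Here $F^A_\pm\to F^D_\pm$ in $L^2(\PP_D)$. Moreover, $\E_D[\,\cdot\mid\Psi_j]$ converges strongly to the identity on $L^2(\PP_D)$. It suffices to check this on the exponentials $e^{\Phi(g)}$ with $g\in C_c^\infty(D)$, which span a dense subspace. For these it follows from $\Var\sum_Q\Phi^Q(g)\le C4^{-j}\|g\|_2^2$. This proves \eqref{goal}.
\end{proof}

\appendix

\section{Inequalities from the random walk representation}\label{app}

We prove Proposition~\ref{prop:walk} by the method of Brydges, Fr\"ohlich and Spencer \cite{BFS82}. Everything here is classical, except perhaps for the form of the last inequality in (iv).

Write $U_\ell(s)=W(s^2)$, so that $W\ge0$ is convex and nondecreasing. Outside at most one point, $W$ is a pointwise limit of smooth functions with the same properties and with bounded derivative. All the claims survive this limit, by dominated convergence. So we assume that $W$ is such a function. For $t:\Z^2\to[0,\infty)$, define $Z_\Lambda(t)$, $\la\cdot\ra_{\Lambda,t}$ and $G_{\Lambda,t}$ by replacing $W(\ph_x^2)$ with $W(\ph_x^2+2t_x)$ in \eqref{model}.

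\subsection*{Monotonicity}
These measures are ferromagnets with even single-site laws. Consider products $\prod_xF_x(\ph_x)$ in which each $F_x$ is even or odd, and is nonnegative and nondecreasing on $[0,\infty)$. By the Griffiths inequalities \cite{Sy76}, such products have nonnegative expectations and covariances. Their expectations therefore increase with the volume, since passing from $B$ to $\Lambda$ switches on ferromagnetic couplings. This proves (i).

The function $W'(\ph_x^2+2t_x)$ is of this type. Differentiating in $t_x$ shows that $G_{\Lambda,t}\le G_\Lambda$. Also $\partial_{t_x}\log Z_\Lambda(t)=-2\la W'(\ph_x^2+2t_x)\ra_{\Lambda,t}$ decreases with $\Lambda$. Hence
\begin{equation}\label{ratio}
\frac{Z_\Lambda(t+t')}{Z_\Lambda(t)}\le\frac{Z_B(t+t')}{Z_B(t)}\qquad\text{if $t'\ge0$ is supported in $B$.}
\end{equation}

Integration by parts gives $k_\Lambda(x,z)=\la\ph_xU_\ell'(\ph_z)\ra_\Lambda\ge0$. The first identity in (ii) follows by applying $G^0_\Lambda$ to the definition of $k_\Lambda$, and the second by summing that definition over $\Lambda$.

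\subsection*{The representation}
Consider the continuous time random walk with generator $J\Delta$, killed on leaving $\Lambda$. Let $P^\Lambda_{xy}$ be the law of its path from $x$ up to time $s$, restricted to paths that end at $y$, and integrated over $s\in(0,\infty)$. Write $\tau(\omega)$ for the vector of local times of a path $\omega$.

For a polynomial $F$, put $h(x,t)=Z_\Lambda(t)\la\ph_xF\ra_{\Lambda,t}$. This function is bounded and vanishes for $x\notin\Lambda$. For $x\in\Lambda$, integration by parts gives
\[
(J\Delta+\partial_{t_x})h(x,t)=-Z_\Lambda(t)\la\partial F/\partial\ph_x\ra_{\Lambda,t}.
\]
The operator on the left generates the walk together with its local times. So Dynkin's formula yields
\begin{equation}\label{bfs}
Z_\Lambda(t)\la\ph_xF\ra_{\Lambda,t}=\sum_y\int P^\Lambda_{xy}(\dd\omega)\,Z_\Lambda(t+\tau(\omega))\,\la\partial F/\partial\ph_y\ra_{\Lambda,t+\tau(\omega)}.
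\end{equation}
In particular,
\begin{equation}\label{onewalk}
\int P^\Lambda_{xy}(\dd\omega)\,Z_\Lambda(t+\tau(\omega))=Z_\Lambda(t)\,G_{\Lambda,t}(x,y)\le Z_\Lambda(t)\,G_\Lambda(x,y).
\end{equation}

Let $x\in B$, and cut a path that leaves $B$ at its first jump out of $B$, say from $x'$ to $z$. The two pieces are distributed according to $J\,P^B_{xx'}\otimes P^\Lambda_{zy}$. Integrate the second piece with \eqref{onewalk}. Then integrate the first, using \eqref{ratio} and \eqref{onewalk} in $B$. The result is
\begin{equation}\label{exit}
\int_{\{\omega\text{ leaves }B\}}P^\Lambda_{xy}(\dd\omega)\,Z_\Lambda(t+\tau(\omega))\le Z_\Lambda(t)\,(K_BG_\Lambda)(x,y).
\end{equation}
Take $t=0$. By \eqref{ratio}, the paths that stay in $B$ contribute at most $G_B(x,y)$ to $G_\Lambda(x,y)$. This proves (iii).

For (iv), put $P_f=\sum_{x,y}f(x)f(y)P^\Lambda_{xy}$. Iterating \eqref{bfs} gives $\la\ph(f)^{2n}\ra_\Lambda=(2n-1)!!\,I_n^\Lambda$, where
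\[
I_n^\Lambda=\int\prod_{i=1}^nP_f(\dd\omega_i)\,\frac{Z_\Lambda\big(\sum_i\tau(\omega_i)\big)}{Z_\Lambda(0)}.
\]
Odd moments vanish, so $\la e^{\ph(f)}\ra_\Lambda=\sum_nI_n^\Lambda/(2^nn!)$. By \eqref{onewalk}, $I_n^\Lambda\le(f,G_\Lambda f)^n$, which is the first bound. The lower bound follows from (i).

For the last bound, split $I_n^\Lambda$ according to which paths leave $B$. Integrate those paths one after another with \eqref{exit}, and apply \eqref{ratio} to the rest. We obtain
\[
I_n^\Lambda\le\sum_{i=0}^n\binom ni(f,K_BG_\Lambda f)^i\,I^B_{n-i}.
\]
Dividing by $2^nn!$ and summing over $n$ completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{ABBD26} O. Abdelghani, R. Bauerschmidt, T. Bodineau and B. Dagallier, \emph{Log-Sobolev inequality for the sinh-Gordon model}, arXiv:2609.28091.

\bibitem{ABHZ26} O. Abdelghani, R. Bauerschmidt, M. Hofstetter and O. Zeitouni, \emph{Mass gap for the hierarchical sinh-Gordon model}, arXiv:2609.17461.

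\bibitem{An55} T. W. Anderson, \emph{The integral of a symmetric unimodal function over a symmetric convex set and some probability inequalities}, Proc. Amer. Math. Soc. 6 (1955).

\bibitem{BOW24} N. Barashkov, J. Oikarinen and M. D. Wong, \emph{Small deviations of Gaussian multiplicative chaos and the free energy of the two-dimensional massless Sinh-Gordon model}, preprint (2024).

\bibitem{BL22} D. Bernard and A. LeClair, \emph{The sinh-Gordon model beyond the self dual point and the freezing transition in disordered systems}, J. High Energy Phys. (2022).

\bibitem{BSS24} V. Betz, T. Schmidt and M. Sellke, \emph{Enhanced binding for a quantum particle coupled to scalar quantized field}, arXiv preprint (2024).

\bibitem{Bi20} M. Biskup, \emph{Extrema of the two-dimensional discrete Gaussian free field}, in: Random Graphs, Phase Transitions, and the Gaussian Free Field, Springer, 2020.

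\bibitem{BiLo18} M. Biskup and O. Louidor, \emph{Full extremal process, cluster law and freezing for the two-dimensional discrete Gaussian free field}, Adv. Math. 330 (2018).

\bibitem{BiLo20} M. Biskup and O. Louidor, \emph{Conformal symmetries in the extremal process of two-dimensional discrete Gaussian free field}, Comm. Math. Phys. 375 (2020).

\bibitem{BEF86} J. Bricmont, A. El Mellouki and J. Fr\"ohlich, \emph{Random surfaces in statistical mechanics: roughening, rounding, wetting, \dots}, J. Stat. Phys. 42 (1986).

\bibitem{BFS82} D. Brydges, J. Fr\"ohlich and T. Spencer, \emph{The random walk representation of classical spin systems and correlation inequalities}, Comm. Math. Phys. 83 (1982).

\bibitem{CLD01} D. Carpentier and P. Le Doussal, \emph{Glass transition of a particle in a random potential, front selection in nonlinear renormalization group, and entropic phenomena in Liouville and sinh-Gordon models}, Phys. Rev. E 63 (2001).

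\bibitem{DS88} B. Derrida and H. Spohn, \emph{Polymers on disordered trees, spin glasses, and traveling waves}, J. Stat. Phys. 51 (1988).

\bibitem{DdV91} C. Destri and H. J. de Vega, \emph{New exact results in affine Toda field theories: free energy and wave-function renormalizations}, Nuclear Phys. B 358 (1991).

\bibitem{DRSV14} B. Duplantier, R. Rhodes, S. Sheffield and V. Vargas, \emph{Renormalization of critical Gaussian multiplicative chaos and KPZ relation}, Comm. Math. Phys. 330 (2014).

\bibitem{GGV24} C. Guillarmou, T. S. Gunaratnam and V. Vargas, \emph{2d Sinh-Gordon model on the infinite cylinder}, arXiv:2405.04076.

\bibitem{KLM21} R. Konik, M. L\'ajer and G. Mussardo, \emph{Approaching the self-dual point of the sinh-Gordon model}, J. High Energy Phys. (2021).

\bibitem{LL10} G. F. Lawler and V. Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.

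\bibitem{Li80} E. H. Lieb, \emph{A refinement of Simon's correlation inequality}, Comm. Math. Phys. 77 (1980).

\bibitem{MRV16} T. Madaule, R. Rhodes and V. Vargas, \emph{Glassy phase and freezing of log-correlated Gaussian potentials}, Ann. Appl. Probab. 26 (2016).

\bibitem{Po21} E. Powell, \emph{Critical Gaussian multiplicative chaos: a review}, Markov Process. Related Fields 27 (2021).

\bibitem{Ro14} T. Royen, \emph{A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions}, Far East J. Theor. Stat. 48 (2014).

\bibitem{Sa09} H. Sakagawa, \emph{Confinement of the two dimensional discrete Gaussian free field between two hard walls}, Electron. J. Probab. 14 (2009).

\bibitem{Se22} M. Sellke, \emph{Almost quartic lower bound for the Fr\"ohlich polaron's effective mass via Gaussian domination}, Duke Math. J. 173 (2024).

\bibitem{Si80} B. Simon, \emph{Correlation inequalities and the decay of correlations in ferromagnets}, Comm. Math. Phys. 77 (1980).

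\bibitem{So82} A. D. Sokal, \emph{An alternate constructive approach to the $\varphi^4_3$ quantum field theory, and a possible destructive approach to $\varphi^4_4$}, Ann. Inst. H. Poincar\'e Sect. A 37 (1982).

\bibitem{Sy76} G. S. Sylvester, \emph{Inequalities for continuous-spin Ising ferromagnets}, J. Stat. Phys. 15 (1976).

\bibitem{Za95} Al. B. Zamolodchikov, \emph{Mass scale in the sine-Gordon model and its reductions}, Internat. J. Modern Phys. A 10 (1995).

\end{thebibliography}

\end{document}
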